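\documentclass[reqno]{amsart}
\usepack[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\trn}{\operatorname{tr}_n}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\gn}{\mathsf n}
\newcommand{\gp}{\mathsf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1.} }

\title[A log-Sobolev inequality for the SK model]{Log-Sobolev Inequalities via Approximate Transport:\\ The Sherrington--Kirkpatrick Model at Every $\beta<1$}
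\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Gibbs measure of the zero-field Sherrington--Kirkpatrick model satisfies a dimension-free log-Sobolev inequality at every inverse temperature $\beta<1$. More generally, up to a constant, its entropy factorizes over arbitrary blocks of spins as that of a product measure does. This strengthens the recently announced spectral gap theorem, which we do not use.

Consequences include Gaussian concentration at all scales, entropy decay at the optimal rate for every block dynamics, and a sampler that reaches total variation error $\eps$ with $O(\log(n/\eps))$ matrix--vector products. The proof combines a transport map built from the TAP free energy with a classification of the locally stationary distributions.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be an $n\times n$ GOE matrix, with $W_{ij}\sim\mathcal N(0,(1+\delta_{ij})/n)$. The Sherrington--Kirkpatrick (SK) model at inverse temperature $\beta$ is the probability measure
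\[
\mu(\sigma)=\frac{1}{2^nZ_n}e^{\frac\beta2\an{\sigma,W\sigma}},\qquad \sigma\in\{\pm1\}^n .
\]
Its high-temperature phase is $\beta<1$. Functional inequalities for $\mu$ come in increasing strengths. A weak Poincar\'e inequality controls the dynamics from a warm start. A Poincar\'e inequality controls all variances. A log-Sobolev inequality (LSI) controls relative entropy, and so remains sharp for distributions that are exponentially far from $\mu$.

Davies, Lee, Sandhu and Shi \cite{DLSSb} proved a weak Poincar\'e inequality for $\beta<1/2$. They compare stochastic localization with an approximation built from the Thouless--Anderson--Palmer (TAP) free energy. Their approximating distributions satisfy an LSI, but only the weakest of the three inequalities survives the transfer to $\mu$. A Poincar\'e inequality has since been announced for all $\beta<1$ \cite{OAIa}. This leaves the following question.
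\begin{center}
\emph{Does $\mu$ itself satisfy a dimension-free LSI in the whole high-temperature phase?}
\end{center}
We show that it does.

\subsection{Main result}
Write $\Ent_\pi f=\E_\pi[f\log f]-\E_\pi f\log\E_\pi f$. For $B\subseteq\{1,\dots,n\}$, let $\Ent_Bf$ be the $\mu$-average of the entropy of $f$ under $\mu(\cdot\mid\sigma_{B^c})$. Let $\sigma^{\oplus i}$ be $\sigma$ with spin $i$ flipped. ``With high probability'' (w.h.p.) means with probability $1-o(1)$ over $W$.

\begin{theorem}[Entropy factorization and LSI for the SK model]\label{t:main}
For every $\beta\in(0,1)$ there is $C=C(\beta)$ such that the following holds w.h.p. For all $f\ge0$ and all weights $\alpha_B\ge0$,
\begin{equation}\label{e:block}
\alpha_*\Ent_\mu f\le C\sum_B\alpha_B\Ent_Bf,\qquad\text{where }\alpha_*=\min_i\sum_{B\ni i}\alpha_B .
\end{equation}
In particular $\Ent_\mu f\le C\sum_i\Ent_{\{i\}}f$, and every $g:\{\pm1\}^n\to\R$ satisfies
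\begin{equation}\label{e:lsi}
\Ent_\mu(g^2)\le C\sum_{i=1}^n\E_\mu\big(g(\sigma)-g(\sigma^{\oplus i})\big)^2 .
\end{equation}
\end{theorem}

We deduce this from an inequality on $\R^n$. For $T\ge2$ put $A=TI+\beta W$, which is positive definite w.h.p. Draw $\sigma\sim\mu$ and then $\ph\sim\mathcal N(A\sigma,A)$. This is the Hubbard--Stratonovich transform. Given $\ph$, the law of $\sigma$ is the product measure $\mu_\ph$ with mean $\tanh\ph$, and $\ph$ has density
\begin{equation}\label{e:rho}
\rho(\ph)=\frac{e^{-nT/2}}{Z_n\sqrt{\det(2\pi A)}}\,e^{-\frac12\an{\ph,A^{-1}\ph}}\prod_i\cosh\ph_i .
\end{equation}

\begin{theorem}[LSI for the Hubbard--Stratonovich measure]\label{t:hs}
For every $\beta\in(0,1)$ there are $T$ and $C$ such that, w.h.p., $\Ent_\rho(g^2)\le C\int|\nabla g|^2d\rho$ for all Lipschitz $g$.
\end{theorem}

This allows us to analyze a very simple algorithm.

\medskip
\noindent\textbf{Algorithm 1 (Alternating sampler).} Let $A=2I+\beta W$ and compute $A^{1/2}$ once. Starting from any $\sigma$, repeat:
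\begin{enumerate}
\item Set $\ph=A\sigma+A^{1/2}z$, with a fresh $z\sim\mathcal N(0,I)$.
\item Resample all spins independently, giving $\sigma_i$ mean $\tanh\ph_i$.
\end{enumerate}

\begin{corollary}[Dynamics, concentration and sampling]\label{c:main}
For $\beta\in(0,1)$, the following hold w.h.p.\ with $C=C(\beta)$.
\begin{enumerate}
\item[(i)] The chain that resamples block $B$ with probability $\alpha_B$ contracts $\KL(\cdot\|\mu)$ by a factor $1-\alpha_*/C$ in each step. For Glauber dynamics the factor is $1-1/(Cn)$.
\item[(ii)] If $|F(\sigma)-F(\sigma^{\oplus i})|\le c_i$ for all $\sigma,i$, then $\mu(|F-\E_\mu F|\ge u)\le2\exp(-u^2/(C\sum_ic_i^2))$ for all $u>0$.
\item[(iii)] For every $\eps\in(0,1)$, Algorithm 1 is within $\eps$ of $\mu$ in total variation after $C\log(n/\eps)$ iterations.
\end{enumerate}
\end{corollary}

\subsection{Discussion}
Linearizing \eqref{e:block} gives a new proof of the spectral gap of \cite{OAIa}. In the other direction, a spectral gap yields \eqref{e:lsi} only with a constant of order $n$. For a Hamming-Lipschitz function, it bounds the probability of a deviation $\eps n$ by $e^{-c\eps\sqrt n}$, whereas Corollary~\ref{c:main} gives $e^{-c\eps^2n}$. The $O(n\log n)$ mixing time of Glauber dynamics, which follows from (i), is already contained in \cite{OAIb}.

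The range of $\beta$ is sharp. At $\beta=1$ Glauber dynamics needs $n^{5/3+o(1)}$ steps \cite{OAIc}, so \eqref{e:block} fails. Our proof uses compactness and gives no explicit $C(\beta)$. It covers Gaussian couplings and zero external field.

\subsection{Related work}
Bauerschmidt and Bodineau \cite{BB} proved \eqref{e:lsi} for $\beta<1/4$, where $\rho$ is log-concave for a suitable $T$. The spectral gap and entropy contraction for Glauber dynamics in that range are due to \cite{EKZ,AJKPV,CE}, and the range was raised to $\beta\approx0.295$ in \cite{AKV}. Inequality \eqref{e:block} is the block factorization of Caputo and Parisi \cite{CP}.

Worst-case mixing was proved for $\beta<1/2$ by Wang \cite{Wang}, and slightly beyond by Boban, Li and Oveis Gharan \cite{BLO}. The preprints \cite{OAIa,OAIb} prove a spectral gap and cutoff for all $\beta<1$. They are the closest results to ours. Our comparison is with their announced theorems, and some of our ingredients may have counterparts in their proofs. We know of no earlier dimension-free entropy inequality covering all $\beta<1$.

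Sampling by algorithmic stochastic localization began with \cite{EMS,Cel}. Total variation guarantees were obtained for $\beta<1/2$ in \cite{DLSSa}, and samplers for all $\beta<1$ are given in \cite{LSS,DHMR,HLY}. The use of weak Poincar\'e inequalities for spin glasses was developed in \cite{HMRW}.

From \cite{DLSSa,DLSSb} we take two ideas: estimates on diagonals of resolvents make the Jarzynski weights of the TAP approximation Lipschitz, and a Lipschitz weight preserves an LSI. Our flow is a TAP version of the Kim--Milman map \cite{KM}. The first moment calculations follow \cite{BM,FMM}, and the use of the Sudakov--Fernique inequality for local TAP convexity follows \cite{CFM,Cel}. Norms of small submatrices control the strong-field regime as in \cite{DLSSa,BAR}. Locally stationary distributions were studied in \cite{LMRRW}. Our treatment of them uses the response equations of \cite{SZ} and the link between entropy production and the fluctuation--dissipation relation found in \cite{CDK}.

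\subsection{Technical overview and organization of paper}
In \S\ref{s:prelim} we introduce the TAP functional and prove matrix estimates that hold simultaneously for all diagonal matrices. They therefore apply at points that depend on $W$ in any way.

In \S\ref{s:local} we prove an LSI away from an exponentially small set. We follow the probability flow of a localization process, with the true magnetization replaced by a TAP solution. In its last stage the process switches off the interaction, so that TAP becomes \emph{exact}. As a result we never have to estimate the true magnetization. Along stable trajectories, $\rho$ is a Lipschitz image of a Lipschitz tilt of a strongly log-concave measure. A first moment calculation shows that the other trajectories have mass $e^{-cn}$.

That exceptional set could still contain traps, and \S\ref{s:macro} excludes them. We show that every distribution with Fisher information $o(n)$ relative to $\rho$ produces approximate TAP solutions. In zero field the only such solution is $0$. This determines the law of the local fields, which in turn bounds the estimation error along stochastic localization and forces the relative entropy to be $o(n)$.

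In \S\ref{s:proof} we join the two inequalities with a partition of unity.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation and standard facts}
Fix $\beta\in(0,1)$. Constants $c,C>0$ may depend on $\beta$ and on parameters already fixed, but not on $n$. Functions and products of vectors act coordinatewise. We write $[x]=\frac1n\sum_ix_i$, $\trn=\frac1n\tr$, and $\diag M\in\R^n$ for the diagonal of $M$. The Jacobian of a vector field $F$ is $\nabla F$. For $\nu=f\pi$, the Fisher information is $\mathcal I(\nu\|\pi)=\E_\nu|\nabla\log f|^2$. We use the following facts.
\begin{enumerate}
\item[(F1)] W.h.p., $\|W\|\le2+o(1)$ and $\log Z_n=n\beta^2/4+o(n)$ \cite{ALR}. For fixed $\alpha\in(0,1)$, a union bound gives $\max_{|S|\le\alpha n}\|W_{S\times S}\|\le C\sqrt{\alpha\log(e/\alpha)}$ w.h.p., with $C$ absolute.
\item[(F2)] If $V$ is $1$-strongly convex and $E$ is $L$-Lipschitz, the probability measure proportional to $e^{-V+E}$ satisfies an LSI, hence a Poincar\'e inequality, with a constant depending only on $L$ \cite{AS}.
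\item[(F3)] (Rothaus \cite[\S5.1]{BGL}.) $\Ent(g^2)\le\Ent((g-\E g)^2)+2\Var g$.
\item[(F4)] (Sudakov--Fernique \cite{Ver}.) For $z\sim\mathcal N(0,I)$, a bounded set of vectors $u$, and a deterministic function $k$,
\[
\E\sup_u\{\an{u,Wu}+k(u)\}\le\E\sup_u\{2n^{-1/2}|u|\an{z,u}+k(u)\}.
\]
\end{enumerate}

Let $\gn_\tau$ be the density of $\mathcal N(0,\tau)$. Let $\gp_\tau(x)=e^{-\tau/2}\cosh(x)\gn_\tau(x)$, the equal mixture of $\mathcal N(\pm\tau,\tau)$. With $z\sim\mathcal N(0,1)$ we have the standard identities
\begin{equation}\label{e:psi}
\int x\tanh x\,d\gp_\tau=\tau,\quad \psi(\tau):=\int\tanh^2d\gp_\tau=\E\tanh(\tau+\sqrt\tau z),\quad \psi'(\tau)=\int\sech^4d\gp_\tau\in(0,1].
\end{equation}

\subsection{The TAP functional}
To $h\in\R^n$ we attach
\[
m=\tanh h,\qquad q=[m^2],\qquad s=1-q,\qquad\gamma=[hm],
\]
and the diagonal matrix $D$ with entries $1-m_i^2$, so that $s=\trn D$. For $b\in[0,\beta]$ define
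\begin{align*}
\Gamma_b(m)&=\sum_i(h_im_i-\log\cosh h_i)-\tfrac b2\an{m,Wm}-\tfrac14nb^2s^2,\\
Y_b(h)&=\nabla_m\Gamma_b=h-bWm+b^2sm,\\
F_b(h)&=\an{Y_b(h),m}-\Gamma_b(m)=\sum_i\log\cosh h_i-\tfrac b2\an{m,Wm}+nb^2sq+\tfrac14nb^2s^2 .
\end{align*}
The TAP equation in a field $y$ is $Y_b(h)=y$. Put
\[
\Sigma=b^2sI-bW,\quad\hat\Sigma=\Sigma-\tfrac{2b^2}nmm^\top,\quad K=I+D^{1/2}\Sigma D^{1/2},\quad\hat K=I+D^{1/2}\hat\Sigma D^{1/2}\preceq K .
\]
Then $\nabla_m^2\Gamma_b=D^{-1}+\hat\Sigma$, $\nabla Y_b=I+\hat\Sigma D$ and $\det\nabla Y_b=\det\hat K$.

Call $h$ \emph{$\kappa$-stable} if $\hat K\succeq\kappa I$. Suppose $\|W\|\le3$. At a $\kappa$-stable point,
\[
G=(\nabla_m^2\Gamma_b)^{-1}=D^{1/2}\hat K^{-1}D^{1/2}\qquad\text{and}\qquad(\nabla Y_b)^{-1}=I-\hat\Sigma G
\]
have bounded norm. Near such a point we may use $y=Y_b(h)$ as a coordinate, and then $\nabla_yF_b=m$ and $\nabla_ym=G$. Since $\hat K\succeq I-6D$ always,
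\begin{equation}\label{e:stab}
\nabla_m^2\Gamma_b\succeq c_0I\quad\Longrightarrow\quad\hat K\succeq c_0D\quad\Longrightarrow\quad\hat K\succeq\tfrac{c_0}{c_0+6}I .
\end{equation}

\subsection{Matrix estimates that are uniform over diagonals}

\begin{lemma}[Uniform concentration of diagonals]\label{l:chain}
Let $\theta$ list the entries of a fixed number of diagonal matrices and scalars, all ranging over $[-1,1]$. Let $M(\theta,W)$ be built from these and $W$ by a fixed sequence of sums, products, transposes, maps $B\mapsto(\trn B)I$, and maps $B\mapsto f(B)$ with $B$ symmetric and $f\in C_c^\infty(\R)$. Let $\E'$ be expectation conditional on $\|W\|\le3$. Then w.h.p.
\[
\sup_\theta|\diag M-\E'\diag M|\le C.
\]
\end{lemma}
\begin{proof}
On the convex set $\{\|W\|\le3\}$, each operation preserves the bounds
\[
\|M\|\le C,\quad\|\partial_\theta M[\alpha]\|\le C\|\alpha\|_\infty,\quad\|\partial_WM[X]\|_F\le C\|X\|_F,\quad\|\partial_\theta\partial_WM[\alpha,X]\|_F\le C\|\alpha\|_\infty\|X\|_F .
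\]
For $f(B)$, write $f(B)=\int\hat f(\xi)e^{i\xi B}d\xi$ and use Duhamel's formula.

The conditioned law of $W$ is $\frac n2$-strongly log-concave in the Frobenius norm. So the process $\an{u,\diag M-\E'\diag M}$, indexed by $\theta$ and $|u|\le1$, has sub-Gaussian increments for the metric $Cn^{-1/2}(\|\theta-\theta'\|_\infty+|u-u'|)$. Without the factor $Cn^{-1/2}$, the $\eps$-covering numbers are at most $(C/\eps)^{Cn}$. Dudley's inequality, in its tail form \cite{Ver}, bounds the supremum by $C$ with probability $1-e^{-n}$.
\end{proof}

\begin{lemma}[Schwinger--Dyson equation]\label{l:sd}
Fix $k\ge0$. W.h.p., for all diagonal $D_0,\dots,D_k$ of norm at most $1$, the words $M_{i,j}=D_iWD_{i+1}\cdots WD_j$ satisfy
\[
\Big|\diag(WM_{0,k})-\sum_{j=1}^k\trn(M_{0,j-1})\diag M_{j,k}\Big|\le C_k .
\]
\end{lemma}
\begin{proof}
By Gaussian integration by parts, the $i$th entry of this vector has expectation $\frac1n\sum_j\E(M_{0,j-1}^\top M_{j,k})_{ii}=O(1/n)$. Conditioning on $\|W\|\le3$ changes it by an exponentially small amount. Apply Lemma~\ref{l:chain}.
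\end{proof}

\begin{lemma}[Resolvent estimates]\label{l:res}
Fix $0<\kappa\le(1-\beta)^2/2$. W.h.p., the following hold for all $b\in[0,\beta]$ and all diagonal $0\preceq D\preceq I$, with $s=\trn D$.
\begin{enumerate}
\item[(a)] $K$ has $O(\sqrt n)$ eigenvalues below $\kappa$. The logarithms of the others sum to $nb^2s^2/2+O(\sqrt n)$.
\item[(b)] Suppose $K\succeq\kappa I$. Put $G_0=D^{1/2}K^{-1}D^{1/2}$ and $U=I-G_0\Sigma$. Then $\tr G_0=ns+O(\sqrt n)$ and $\tr(WG_0)=nbs^2+O(\sqrt n)$. Moreover, the vectors
\[
\diag(U^\top U)-(1+b^2\trn G_0^2)\mathbf 1,\qquad\diag(U^\top WU)-(2bs+b^2\trn(WG_0^2))\mathbf 1
\]
have Euclidean norm $O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
First fix $b$ and $D$, with $D\succ0$ by continuity. For a unit vector $v$ and $u=D^{1/2}v$,
\[
1+b^2s|u|^2-2b\sqrt s\,|u|=(1-b\sqrt s\,|u|)^2\ge(1-\beta)^2 .
\]
Since $\an{z,u}\le|D^{1/2}z|$, (F4) gives $\E\lambda_{\min}(K)\ge(1-\beta)^2-o(1)$. By Gaussian concentration, the event $\{K\succeq\frac32\kappa I,\ \|W\|\le3\}$ has probability $1-e^{-cn}$. We work on this event, where all quantities below are bounded, and write $\simeq$ for equality up to $O(n^{-1/2})$ in $L^2$.

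Let $G^{(i)}$ be the inverse of $D^{-1}+\Sigma$ with row and column $i$ deleted, padded with zeros. Let $w$ be the $i$th column of $W$. Since $U=G_0D^{-1}$, Schur's formula gives
\begin{equation}\label{e:schur}
Ue_i=U_{ii}(e_i+bG^{(i)}w),\qquad U_{ii}^{-1}=1+D_{ii}\big(b^2s-bW_{ii}-b^2\an{w,G^{(i)}w}\big).
\end{equation}
The matrices $B=G^{(i)}$, $(G^{(i)})^2$, $G^{(i)}WG^{(i)}$ do not involve $w$, and they are bounded by interlacing. Hence $\an{w,Bw}\simeq\trn B$. Replacing $G^{(i)}$ by its rank-one perturbation $G_0$ changes these traces by $O(1/n)$.

Put $\Delta=\trn G_0-s$. The second identity in \eqref{e:schur} gives $U_{ii}-1\simeq b^2\Delta(G_0)_{ii}$, and so $\Delta\simeq b^2\Delta\trn(DG_0)$. The first gives $(G_0^2)_{ii}\simeq(G_0)_{ii}^2(1+b^2\trn G_0^2)$. Averaging over $i$ shows that $\frac{b^2}n\sum_i(G_0)_{ii}^2\le1$ up to the same error. By Cauchy--Schwarz, $b^2\trn(DG_0)\le\beta$ up to that error. Therefore $\Delta\simeq0$ and $U_{ii}\simeq1$. Now \eqref{e:schur} yields
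\[
(U^\top U)_{ii}\simeq1+b^2\trn G_0^2,\qquad(U^\top WU)_{ii}\simeq2bs+b^2\trn(WG_0^2),\qquad(WG_0)_{ii}\simeq bsD_{ii}.
\]
In particular $\frac1n\partial_b\log\det K=\trn(G_0(2bs-W))\simeq bs^2$.

To make these estimates uniform, replace $1/x$ and $\log x$ by functions in $C_c^\infty$ that agree with them on $[\kappa,5]$. Dominate the indicator of $[-5,\kappa]$ by a function in $C_c^\infty$ that vanishes above $\frac32\kappa$. The calculation above gives the expectations of the resulting quantities, after integration in $b$ in the case of the logarithm. Lemma~\ref{l:chain} bounds all deviations by $O(1)$ for diagonals, and hence by $O(\sqrt n)$ for traces.
\end{proof}

\begin{lemma}[Lipschitz weights]\label{l:omega}
Fix $\kappa$ as above, and let $\omega_1=\tr G-ns$ and $\omega_2=\tr(WG)-nbs^2$. W.h.p., $|\omega_j|\le C\sqrt n$ and $|\nabla_h\omega_j|\le C$ for all $b\in[0,\beta]$ and all $\kappa$-stable $h$.
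\end{lemma}
\begin{proof}
A variation $\delta h$ gives $\|\delta D\|_F\le|\delta h|$ and $\delta G_0=U\,\delta D\,U^\top-b^2\trn(\delta D)G_0^2$. With $G_0$ in place of $G$, the variations of $\omega_1,\omega_2$ are thus the inner products of $\diag\delta D$ with the two vectors in Lemma~\ref{l:res}(b). This proves the bounds for $G_0$. Finally,
\[
G-G_0=\frac{2b^2}{n}\,\frac{G_0mm^\top G_0}{1-2b^2\an{m,G_0m}/n}.
\]
The denominator equals $\det\hat K/\det K$, which is at least $\kappa/5$ by interlacing. Since $\|\delta G_0\|\le C|\delta h|$, this term contributes $O(1)$ to each $\omega_j$ and to its gradient.
\end{proof}

\subsection{A change of variables}

\begin{lemma}[Exponential integrals]\label{l:cov}
For $\tau>0$ and $\lambda<1$ let
$\mathcal J(h)=\frac{\lambda\gamma}\tau-\frac{\lambda^2q}{2\tau}-\frac{\lambda^2s}{2(1-\lambda_+)}$. Then
\[
\int\gn_\tau^{\otimes n}(h)e^{n(\mathcal J-\lambda s)}dh\le1,\qquad\int\gp_\tau^{\otimes n}(h)e^{n(\mathcal J-\lambda)}dh\le1 .
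\]
\end{lemma}
\begin{proof}
Substitute $h'=h-\lambda\tanh h$ in $\int\gn_\tau^{\otimes n}(h')dh'=1$. Bound the Jacobian using $\log(1-\lambda d)\ge-\lambda d-\frac{\lambda^2d}{2(1-\lambda_+)}$ for $d\in[0,1]$. For $\gp_\tau$, use also $\log\cosh h_i'\ge\log\cosh h_i-\lambda m_i^2$.
\end{proof}

We will let $\tau$ and $\lambda$ be Lipschitz functions of $(q,\gamma)$, on regions where $|h|\le C\sqrt n$, $\tau\ge c$ and $-C\le\lambda\le1-c$. There the bounds hold with right side $O(n^2)$. Indeed, cut the range of $(q,\gamma)$ into squares of side $1/n$. Freezing the parameters on a square changes the integrand by a bounded factor.

\section{Log-Sobolev inequality away from an exponentially small set}\label{s:local}

\begin{theorem}[Local LSI]\label{t:local}
If $T=T(\beta)$ is large enough, there are $c,C>0$ such that w.h.p.\ the following holds. There is a bounded set $\mathcal K\subseteq\R^n$ with $\rho(\mathcal K^c)\le e^{-cn}$ such that every Lipschitz $g$ supported within distance $c\sqrt n$ of $\mathcal K$ satisfies
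\[
\Ent_\rho(g^2)\le C\int|\nabla g|^2d\rho+\int g^2d\rho,\qquad\text{and}\qquad\int g^2d\rho\le C\int|\nabla g|^2d\rho\quad\text{if }\int g\,d\rho=0 .
\]
\end{theorem}

\subsection{The TAP flow}
Let $q_0=(1-\beta)^2/8$ and $t_0=(1-\beta^2)q_0/8$. Define
\[
(Q_t,b_t)=\begin{cases}(tI,\ \beta),&t_0\le t\le T,\\ (TI+(t-T)\beta W,\ \beta(T+1-t)),&T\le t\le T+1.\end{cases}
\]
Given an observation $y\sim\mathcal N(Q_t\sigma,Q_t)$, the spins form an SK model at inverse temperature $b_t$ in the field $y$. The TAP approximation to the log-density of the observation, at $y=Y_{b_t}(h)$, is
\[
\ell_t(h)=F_{b_t}(h)-\tfrac12\an{y,Q_t^{-1}y}-\tfrac12\log\det(2\pi Q_t)-\tfrac n2\min(t,T)-\tfrac14n\beta^2 .
\]
At $t=T+1$ we have $b_t=0$, $Q_t=A$ and $y=h$. By \eqref{e:rho} the approximation is then exact:
\[
\log\rho=\ell_{T+1}+z_n,\qquad z_n:=n\beta^2/4-\log Z_n=o(n).
\]
A \emph{trajectory} is a continuous curve $h_t$ for which $y_t=Y_{b_t}(h_t)$ solves
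\begin{equation}\label{e:flow}
\dot y_t=\tfrac12\dot Q_t(m_t+Q_t^{-1}y_t).
\end{equation}
Near stable points this is an ODE for $h_t$, smooth on each of the two time intervals. We run it backward from $h_{T+1}=\ph$.

\begin{lemma}[Transport along stable trajectories]\label{l:flow}
Fix $\kappa$ as in Lemma~\ref{l:res}. W.h.p., the following hold for every $t$, on the set of $\ph$ whose trajectory is $\kappa$-stable on $[t,T+1]$. The map $\ph\mapsto h_t$ is injective. The matrices $\partial y_t/\partial\ph$ and $\partial h_t/\partial\ph$ and their inverses have norm at most $C$. Moreover,
\[
\frac{\rho(\ph)}{\det(\partial y_t/\partial\ph)}=e^{\ell_t(h_t)+E_t(\ph)+z_n},\qquad|E_t|\le C\sqrt n,\qquad|\nabla E_t|\le C .
\]
\end{lemma}
\begin{proof}
Injectivity is uniqueness for the ODE. In the local coordinate $y$, the vector field \eqref{e:flow} has Jacobian $\frac12\dot Q(G+Q^{-1})$, which is bounded. This gives the norm bounds. Using $\nabla_y\ell=m-Q^{-1}y$ and Liouville's formula, all terms containing $Q^{-1}$ cancel in
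\[
\frac d{dt}\Big(\ell_t(h_t)+\log\det\frac{\partial y_t}{\partial\ph}\Big)=\partial_tF|_y-\frac n2\mathbf 1_{t<T}+\frac12\an{m,\dot Qm}+\frac12\tr(\dot QG).
\]
For $t<T$ this is $\omega_1/2$. For $t>T$ we have $\partial_tF|_y=-\frac\beta2(\an{m,Wm}+nb_ts^2)$, and it is $\beta\omega_2/2$. Let $E_t$ be its integral over $[t,T+1]$, and apply Lemma~\ref{l:omega}.
\end{proof}

\subsection{Most trajectories are stable}
For $t\in[t_0,T]$ and $h\in\R^n$, put
\[
\tau=t+\beta^2q,\qquad\tau'=\tau+\beta^2q,\qquad\lambda=\beta^2(\gamma-\tau)/\tau'.
\]
Fix $h\ne0$. The weight $e^{\ell_t(h)}$ depends on $W$ only through $w=\beta Wm\sim\mathcal N(0,\beta^2(qI+mm^\top/n))$, by the factor
\[
e^{-\an{w,m}/2}\,\gn_t^{\otimes n}(h+\beta^2sm-w).
\]
The exponential has expectation $e^{n\beta^2q^2/4}$ and shifts the mean of $w$ to $-\beta^2qm$. Averaging the second factor then gives the density of $\mathcal N(0,\tau I+\beta^2mm^\top/n)$ at $h+\beta^2m$. Expanding it, we find
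\begin{equation}\label{e:annealed}
\E\,e^{\ell_t(h)+n\beta^2s^2/2}=\sqrt{\tau/\tau'}\;\gp_\tau^{\otimes n}(h)\exp\Big(\frac{n\lambda^2\tau'}{2\beta^2\tau}\Big).
\end{equation}

Let $\mathbb P_{t,h}$ be the law of $W$ reweighted by $e^{\ell_t(h)}$, and let $\Pi$ project onto $m^\perp$. This law is Gaussian, with covariance at most that of the GOE. Under it, $\Pi W\Pi$ keeps its original law and is independent of $w$. With $z'\sim\mathcal N(0,I)$,
\begin{equation}\label{e:tilt}
\Pi w=\frac{\beta^2q}\tau\Big(h-\frac\gamma qm\Big)+\beta\sqrt{\frac{qt}\tau}\,\Pi z',\qquad[wm]=-\beta^2q^2+\frac{2\beta^2q(\gamma+\beta^2q)}{\tau'}+O_{L^2}(n^{-1/2}).
\end{equation}
Call $h$ \emph{$\eps$-typical} if the empirical law of its coordinates is within $\eps$ of $\gp_\tau$ in the $2$-Wasserstein distance.

\begin{lemma}[Typical points are robustly stable]\label{l:robust}
There are $\eps,\eta,c_0,c>0$ such that the following holds for large $n$, every $t\in[t_0,T]$ and every $\eps$-typical $h$. With $\mathbb P_{t,h}$-probability at least $1-e^{-cn}$, we have $\nabla_m^2\Gamma_\beta\succeq c_0I$ at every $h'$ with $|h'-h|\le\eta\sqrt n$.
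\end{lemma}
\begin{proof}
Call an error negligible if its expectation tends to $0$ as $n\to\infty$ and then $\eps,\eta\to0$, uniformly in all other parameters. By \eqref{e:psi}, $\gamma=\tau+O(\eps)$ and $q\ge\psi(t_0)/2$ for small $\eps$.

Let $d$ and $d'$ be the vectors $\sech^2h$ and $\sech^2h'$. Take $v$ with $[v^2]=1$ and write $[vm]=\alpha\sqrt q$, where $|\alpha|\le1$. Up to $O(\eta)$, the value of $-\frac1n\an{v,\nabla_m^2\Gamma_\beta\,v}$ at $h'$ is
\[
\frac\beta n\an{\Pi v,W\Pi v}+\frac{2\alpha}{\sqrt q}[v\,\Pi w]+\frac{\alpha^2}q[wm]+2\alpha^2\beta^2q-\beta^2s-[v^2/d'] .
\]
We bound the expected supremum over $(v,h')$. By (F4), applied conditionally on $w$, we may replace the first term by $2\beta\sqrt{1-\alpha^2}[z\,\Pi v]$. Insert \eqref{e:tilt} and drop $\Pi$ from the two noise terms. For a small $\theta>0$, add the zero quantities $2\alpha\beta^2\sqrt q\,([vm]-\alpha\sqrt q)$ and $\theta([v^2]-1)$. Up to a negligible error, the result is
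\begin{equation}\label{e:sf}
-\alpha^2\beta^2q-\beta^2s-\theta+2[v\zeta]-[v^2(1/d'-\theta)]\ \le\ -\alpha^2\beta^2q-\beta^2s-\theta+\Big[\frac{\zeta^2d'}{1-\theta d'}\Big],
\end{equation}
where
\[
\zeta=\alpha\beta^2\sqrt q\,(h/\tau+m)+\alpha\beta\sqrt{t/\tau}\,z'+\beta\sqrt{1-\alpha^2}\,z .
\]
The noise in $\zeta$ has variance $\beta^2(1-\alpha^2\beta^2q/\tau)$ in each coordinate.

Typicality controls the tails of $\zeta^2$, and $[(d-d')^2]\le\eta^2$. So we may replace $d'$ by $d$, and coordinate averages by expectations under $\gp_\tau$ and the noise, at negligible cost. The function $\sech^2(x)\gp_\tau(x)$ has logarithmic derivative $-(x/\tau+\tanh x)$. Integration by parts therefore gives
\[
\int(x/\tau+\tanh x)^2\sech^2x\,d\gp_\tau=\int(1/\tau+\sech^2x)\sech^2x\,d\gp_\tau\le s/\tau+1+O(\eps).
\]
Up to negligible errors, it follows that $[\zeta^2d]\le\beta^2s+\alpha^2\beta^4q$, and also $[\zeta^2]\le\beta^2+C\alpha^2$. Since $\frac d{1-\theta d}\le d+\frac\theta{1-\theta}$, the right side of \eqref{e:sf} is at most
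\[
-\alpha^2\beta^2q(1-\beta^2)-\theta+\frac\theta{1-\theta}(\beta^2+C\alpha^2).
\]
For a small fixed $\theta$, this is at most $-\theta(1-\beta^2)/2$ for all $\alpha$. Now choose $\eps$ and $\eta$ small. The original supremum is $1$-Lipschitz in $W$, so Gaussian concentration finishes the proof.
\end{proof}

Decrease $\eps$ and $\eta$ so that $\eps\le t_0$ and $\eta\le q_0/4$. Fix $\kappa=\min\{c_0/(c_0+6),(1-\beta)^2/2\}$ and $\lambda_0=(1-\beta^2)/2$. Given $C_0$, define
\begin{align*}
\mathcal O_t&=\{h:\ |h|\le C_0\sqrt n,\ |\lambda|\le\lambda_0\},\\
\mathcal T_t&=\{h:\ |\lambda|\le\lambda_0/2,\ q\le2t/(1-\beta^2),\ \text{all points within $\eta\sqrt n$ of $h$ are $\kappa$-stable}\}.
\end{align*}

\begin{lemma}[First moment bound]\label{l:first}
For every $C_0$ there is $c>0$ such that, for each fixed $t\in[t_0,T]$, w.h.p.
\[
\int_{\mathcal O_t\setminus\mathcal T_t}e^{\ell_t(h)+n\beta^2s^2/2}dh\le e^{-cn}.
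\]
\end{lemma}
\begin{proof}
By Markov's inequality, it suffices to bound the expectation on $\{\|W\|\le3\}$. On $\mathcal O_t$,
\[
(\mathcal J-\lambda)-\frac{\lambda^2\tau'}{2\beta^2\tau}=\frac{\lambda^2}2\Big(\frac1{\beta^2}-\frac s{1-\lambda_+}\Big)\ge c\lambda^2 .
\]
By \eqref{e:annealed} and Lemma~\ref{l:cov}, the region $|\lambda|\ge\delta$ contributes at most $O(n^2)e^{-c\delta^2n}$.

On the region $|\lambda|<\delta$, with $\delta\le\lambda_0/2$, the right side of \eqref{e:annealed} is at most $e^{C\delta^2n}\gp_\tau^{\otimes n}(h)$. Freeze $\tau$ on intervals of length $1/n$. The points that are not $\eps$-typical have exponentially small $\gp_\tau^{\otimes n}$-measure, by concentration of the empirical law. A typical point has $q\le\psi(\tau)+\eps\le\tau+t$, so $q\le2t/(1-\beta^2)$. By Lemma~\ref{l:robust} and \eqref{e:stab}, it violates the last condition in $\mathcal T_t$ with exponentially small $\mathbb P_{t,h}$-probability. Neither exponential rate depends on $\delta$, so a small $\delta$ proves the lemma.
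\end{proof}

Call a trajectory on $[t_0,T+1]$ \emph{$r$-safe} if all points within $r\sqrt n$ of $h_t$ are $\kappa$-stable for every $t$, and all points within $r\sqrt n$ of $h_{t_0}$ have $q<q_0$.

\begin{proposition}[Survival]\label{p:safe}
For large $T$, w.h.p.\ there is a bounded set $\mathcal K$ with $\rho(\mathcal K^c)\le e^{-cn}$ whose points have $\eta/2$-safe trajectories.
\end{proposition}
\begin{proof}
\step{The interval $[T,T+1]$}
Recall that $\ph=T\sigma+\beta W\sigma+A^{1/2}z$. Outside a set of $\rho$-measure $e^{-cn}$, there is a sign vector $\sigma$ with $|\ph-T\sigma|\le3\sqrt{Tn}$. On this time interval $|\dot y_t|\le6\sqrt n$ and $|h_t-y_t|\le4\sqrt n$. So every $h$ within $\sqrt n$ of $h_t$ has $|h-T\sigma|\le4\sqrt{Tn}$.

At most $64n/T$ coordinates of such an $h$ lie in $[-T/2,T/2]$. By (F1), $\|D^{1/2}WD^{1/2}\|$ is small when $T$ is large, and so is $\an{m,Dm}/n\le s$. Hence $\hat K\succeq\frac12I$, and the trajectory reaches time $T$. There $\gamma=T+O(\sqrt T)$, so $|\lambda|\le\lambda_0$. These are the only requirements on $T$.

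\step{The interval $[t_0,T]$}
By \eqref{e:flow} and Gr\"onwall's inequality, $|h_t|\le C_0\sqrt n$ for a constant $C_0$, as long as the trajectory exists. While it is $\kappa$-stable, $|\dot h_t|\le C\sqrt n$. Choose a fine grid $t_0<\dots<t_N=T$ that does not depend on $n$. If $h_{t_j}\in\mathcal T_{t_j}$, the trajectory stays within $\eta\sqrt n/2$ of $h_{t_j}$ until time $t_{j-1}$, and $h_{t_{j-1}}\in\mathcal O_{t_{j-1}}$. Also $h_T\in\mathcal O_T$.

A trajectory that lies in $\mathcal T_{t_j}$ at every grid time is $\eta/2$-safe. Any other trajectory remains $\kappa$-stable until a grid time $t$ at which it lies in $\mathcal O_t\setminus\mathcal T_t$. By Lemmas~\ref{l:flow} and~\ref{l:res}(a), the image of $\rho$ under $\ph\mapsto h_t$, restricted to such trajectories, has density at most
\[
e^{\ell_t(h)+o(n)}\det\hat K\le e^{\ell_t(h)+n\beta^2s^2/2+o(n)} .
\]
Apply Lemma~\ref{l:first} at each grid time.
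\end{proof}

\subsection{Proof of the local inequality}
\begin{proof}[Proof of Theorem~\ref{t:local}]
\step{A log-concave reference measure}
On the convex set $\{m\in[-1,1]^n:q\le q_0\}$,
\[
\nabla_m^2\Gamma_\beta\succeq(1+\beta^2-\beta\|W\|-3q_0)I\succeq\tfrac12(1-\beta)^2I .
\]
So $Y_\beta$ is injective on $\{q<q_0\}$. The function $\tilde F(y)=\max_{q\le q_0}\{\an{y,m}-\Gamma_\beta(m)\}$ has a $2(1-\beta)^{-2}$-Lipschitz gradient, and $\tilde F(Y_\beta(h))=F_\beta(h)$ when $q<q_0$. By the choice of $t_0$, $V(y)=|y|^2/(2t_0)-\tilde F(y)$ is $1$-strongly convex. On $\{q<q_0\}$, the functions $\ell_{t_0}$ and $-V\circ Y_\beta$ differ by a constant.

\step{Perturbing safe trajectories}
Take an $r$-safe trajectory and move $\ph$ along a segment of length $r\sqrt n/C_1$, with $C_1$ large. By Lemma~\ref{l:flow}, each $h_t$ moves by at most $r\sqrt n/2$ as long as stability persists. By continuity, the perturbed trajectories exist and are $r/2$-safe. The same holds if we move $y_{t_0}$ instead and run the flow forward. Thus $\Phi(\ph)=y_{t_0}$, defined on all safe trajectories, is a diffeomorphism between open sets, with $\|\nabla\Phi^{-1}\|\le C$.

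Let $\mathcal K_1$ be the set of $\ph$ with an $\eta/4$-safe trajectory. It contains the $2c\sqrt n$-neighborhood of the set $\mathcal K$ from Proposition~\ref{p:safe}, for some $c>0$. The function $E_{t_0}\circ\Phi^{-1}$ is $C$-Lipschitz on $\Phi(\mathcal K_1)$. Indeed, two points at distance at most $\eta\sqrt n/(4C_1)$ are joined by a segment on which its gradient is bounded. For more distant points, use $|E_{t_0}|\le C\sqrt n$. Let $E$ be a $C$-Lipschitz extension to $\R^n$.

\step{Transfer}
By (F2), the probability measure $\pi\propto e^{-V+E}$ satisfies a dimension-free LSI and Poincar\'e inequality. By Lemma~\ref{l:flow}, $\Phi$ maps $\rho|_{\mathcal K_1}$ to $a\pi|_{\Phi(\mathcal K_1)}$ for a constant $a\ge\rho(\mathcal K_1)\ge\frac12$. Extend $\tilde g=g\circ\Phi^{-1}$ by zero. Then
\[
\Ent_\rho(g^2)=a\Ent_\pi(\tilde g^2)-\log a\int g^2d\rho,\qquad a\int|\nabla\tilde g|^2d\pi\le C\int|\nabla g|^2d\rho,\qquad a\int\tilde g\,d\pi=\int g\,d\rho .
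\]
Both inequalities follow.
\end{proof}

\section{Absence of metastable states}\label{s:macro}

\begin{theorem}[LSI with a small extensive defect]\label{t:macro}
Fix $T\ge4$. For every $\eps>0$ there is $C_\eps$ such that, w.h.p., all Lipschitz $g$ satisfy
\[
\Ent_\rho(g^2)\le C_\eps\int|\nabla g|^2d\rho+\eps n\int g^2d\rho .
\]
\end{theorem}

\subsection{Approximate TAP solutions in zero field}

\begin{lemma}[No nonzero approximate solutions]\label{l:noTAP}
For every $q_1>0$ there is $\delta>0$ such that, w.h.p., no $h$ satisfies both $q\ge q_1$ and $|Y_\beta(h)|\le\delta\sqrt n$.
\end{lemma}
\begin{proof}
Let $r>0$ be small and $\delta=r^2$. Constants below do not depend on $r$. For a large constant $C_2$ define
\[
\mathcal H=\{h:\ |h|\le6\sqrt n,\ q\ge q_1/2,\ |Y_\beta(h)|\le(r+C_2r^2)\sqrt n\},\qquad X=(2\pi er^2)^{-n/2}\int_{\mathcal H}e^{n\beta^2s^2/2}dh .
\]

\step{One solution makes $X$ large}
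Suppose $h_0$ has $q\ge q_1$ and $|Y_\beta(h_0)|\le\delta\sqrt n$. Evaluate $D,\Sigma,K$ and $s_0=\trn D$ at $h_0$. Let $f(x)=1/\max(x,\kappa)$ and $P=I-\Sigma D^{1/2}f(K)D^{1/2}$. Then $\|P\|\le C$, and
\[
(I+\Sigma D)P=I+\Sigma D^{1/2}(I-Kf(K))D^{1/2},\qquad\det P=\det\big(I-(K-I)f(K)\big).
\]
By Lemma~\ref{l:res}(a), the first matrix differs from $I$ in rank $O(\sqrt n)$, and $\det P\ge e^{-n\beta^2s_0^2/2-o(n)}$.

Let $h=h_0+rPz$ with $z\sim\mathcal N(0,I)$. The coordinates of $Pz$ have bounded fourth moments. By Taylor's theorem, the following hold with probability at least $\frac12$:
\[
|z|^2=n+o(n),\qquad|\tanh h-\tanh h_0-rDPz|\le Cr^2\sqrt n,\qquad|s-s_0|\le Cr^2 .
\]
In the last bound, the term linear in $z$ has variance $O(1/n)$. On this event $|Y_\beta(h)-rz|\le Cr^2\sqrt n$, so $h\in\mathcal H$. The density of $h$ there is at most $(2\pi er^2)^{-n/2}e^{o(n)}/\det P$. Hence $X\ge e^{-Crn}$.

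\step{The first moment of $X$}
Put $\lambda=\frac12(\gamma/q-\beta^2s)$. Since $\gamma\ge q$, we have $\lambda\ge(1-\beta^2)/2$. If $h\in\mathcal H$ and $\|W\|\le2+r$, pairing $Y_\beta(h)$ with $m$ gives $\gamma+\beta^2sq\le2\beta q+Cr$. For small $r$, this implies
\begin{equation}\label{e:lam}
1-\lambda\ge\beta^2s+(1-\beta)/2 .
\end{equation}
For fixed $h$, membership in $\mathcal H$ requires $\beta Wm$ to lie in a ball of radius $(r+C_2r^2)\sqrt n$ around $h+\beta^2sm$. The density of $\beta Wm$ at the center is
\[
(2\pi\beta^2q)^{-n/2}2^{-1/2}\exp\Big(-\frac{|h+\beta^2sm|^2}{2\beta^2q}+\frac{n(\gamma+\beta^2sq)^2}{4\beta^2q^2}\Big)\le\gn_{\beta^2q}^{\otimes n}(h)\,e^{n\lambda^2/\beta^2-n\beta^2s^2/2},
\]
and it varies by a factor at most $e^{Crn}$ on the ball. Therefore
\[
\E\big[X\mathbf 1_{\|W\|\le2+r}\big]\le e^{Crn}\int\gn_{\beta^2q}^{\otimes n}(h)\,e^{n\lambda^2/\beta^2}dh,
\]
where the integral is over $|h|\le6\sqrt n$, $q\ge q_1/2$ and \eqref{e:lam}. With $\tau=\beta^2q$,
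\[
(\mathcal J-\lambda s)-\frac{\lambda^2}{\beta^2}=\frac{\lambda^2}{2\beta^2}\Big(1-\frac{\beta^2s}{1-\lambda}\Big)\ge c(\beta)>0 .
\]
By Lemma~\ref{l:cov}, the integral is at most $O(n^2)e^{-c(\beta)n}$. For small $r$, Markov's inequality shows that w.h.p.\ $X$ is below the bound of the first step.
\end{proof}

\subsection{Locally stationary distributions}
For the rest of this section, $W=W_n$ is a deterministic sequence. We assume that it satisfies (F1), and eventually satisfies Lemma~\ref{l:sd} for each $k$ and Lemma~\ref{l:noTAP} for each $q_1$. By a diagonal argument, there are events of probability $1-o(1)$ such that every sequence chosen from them has these properties.

For $y\in\R^n$, let
\[
\rho_y(\ph)\propto e^{-\frac12\an{\ph,A^{-1}\ph}}\prod_i\cosh(\ph_i+y_i),\qquad M(\ph)=\tanh(\ph+y).
\]
The diffusion $d\ph_a=(AM(\ph_a)-\ph_a)\,da+\sqrt{2A}\,dB_a$ is reversible for $\rho_y$. Let $L$ be its generator and $P_a$ its semigroup. Put $\Lambda_a=\nabla M(\ph_a)$, a diagonal matrix, and let $J_{a,u}$ solve
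\[
\partial_aJ_{a,u}=(A\Lambda_a-I)J_{a,u},\qquad J_{u,u}=I.
\]
Define $M_a=P_aM$ and $r_a=\trn\nabla M_a$. Then $\nabla M_a(\ph)=\E_\ph[\Lambda_aJ_{a,0}]$.

The drift is $C$-Lipschitz. So on bounded time intervals $\|J_{a,u}\|\le C$, and $\trn(\Lambda_aJ_{a,u})$ is an $O(n^{-1/2})$-Lipschitz function of the path in the supremum norm. Consequently $r_a$ and $[M_a^2]$ are \emph{observables}, by which we mean bounded $O(n^{-1/2})$-Lipschitz functions of $\ph$.

\begin{definition}
Consider a sequence $(y,\nu)=(y_n,\nu_n)$ with $|y|=O(\sqrt n)$ and $\nu=f\rho_y$, where each $f$ is smooth and positive with $\nabla\log f$ bounded. It is \emph{locally stationary} if $\mathcal I(\nu\|\rho_y)=o(n)$. It is \emph{pure} if, in addition, $\Var_\nu r_a\to0$ and $\Var_\nu[M_a^2]\to0$ for every rational $a\ge0$.
\end{definition}

\begin{lemma}[Purification]\label{l:pure}
Let $(y,\nu)$ be locally stationary, and let $k_1,k_2,\dots$ be observables. There are decompositions $\nu=\E\nu_z$ with $\E\,\mathcal I(\nu_z\|\rho_y)=o(n)$ and $\E\Var_{\nu_z}k_j\to0$ for each $j$.
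\end{lemma}
\begin{proof}
Condition on $z_j=k_j(\ph)+n^{-1/2}\xi_j$ for $j\le j_n$, where the $\xi_j$ are independent standard Gaussians. The average conditional variances are at most $1/n$. The average Fisher information increases by $n\sum_{j\le j_n}\E|\nabla k_j|^2$, which is $o(n)$ if $j_n\to\infty$ slowly.
\end{proof}

We always include $r_a$ and $[M_a^2]$, for rational $a$, among the $k_j$. By Markov's inequality there are then sets of $z$ of probability $1-o(1)$ from which every selection is pure. So a limit that holds for all pure sequences holds for $\nu_z$ in probability.

\begin{proposition}[Structure of pure sequences]\label{p:pure}
Let $(y,\nu)$ be pure. Along a subsequence, there is $\bar q\in[0,1]$ such that the following hold, with $v=T+\beta^2(1-\bar q)$.
\begin{enumerate}
\item[(i)] $\limsup\frac1n|\E_\nu M|^2\le\bar q$.
\item[(ii)] For every $\delta>0$ and all large $n$, some $h$ has $|Y_\beta(h)-y|\le\delta\sqrt n$ and $|q-\bar q|\le\delta$.
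\item[(iii)] Let $\ph\sim\nu$, $\sigma\sim\mu_{\ph+y}$, and let $i$ be a uniform site. Then $\sigma_i(\ph_i+y_i)$ converges in law to the sum of $\mathcal N(v,v)$ and an independent variable $\xi$ with $\E\tanh\xi=\bar q$. If $\bar q=0$, then $\xi=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Expectations refer to the diffusion started from $\ph\sim\nu$. Write $\mathcal I=\mathcal I(\nu\|\rho_y)$. For smooth vector fields $F$ and $V$, integration by parts gives
\begin{equation}\label{e:ibp}
\E\an{V,LF}=-\E\tr(\nabla F\,A\,\nabla V^\top)+O\Big(\sup\|\nabla F\|\sqrt{\mathcal I\,\E|V|^2}\Big).
\end{equation}
Taking $F=V=\ph$ shows that $\E|\ph|^2=O(n)$. In all later uses the error is $o(n)$. For a scalar function $k$, integrating $\E LP_uk$ by parts in the same way gives
\begin{equation}\label{e:cons}
|\E P_ak-\E k|\le C_a\operatorname{Lip}(k)\sqrt{\mathcal I}.
\end{equation}

\step{Correlation}
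By \eqref{e:ibp},
\[
\partial_a\E[M_aM_{a'}]=-\E\trn(\nabla M_a\,A\,\nabla M_{a'}^\top)+o(1),
\]
locally uniformly in $a,a'$. The main term is bounded and symmetric in $a,a'$. So along a subsequence $\E[M_aM_{a'}]\to\mathcal C(a+a')$ for a continuous function $\mathcal C$. Taking $a=a'$ shows that $\mathcal C$ is nonnegative and nonincreasing. Let $\bar q=\mathcal C(\infty)$ and $\bar s=1-\bar q$. Applying \eqref{e:cons} to linear functionals of $M$ gives $|\E M_a-\E M|=o(\sqrt n)$. Jensen's inequality now proves (i).

Let $S=\int_R^{R+1}M_u\,du$. Since $A\succeq I$,
\begin{equation}\label{e:slow}
\limsup_n\E\trn(\nabla S\,\nabla S^\top)\le\tfrac12\big(\mathcal C(2R)-\mathcal C(2R+2)\big),
\end{equation}
which tends to $0$ as $R\to\infty$. Also $\E[(M_a-M_u)^2]\to\mathcal C(2a)+\mathcal C(2u)-2\mathcal C(a+u)$. Hence
\begin{equation}\label{e:cauchy}
\limsup_n\E[(M_a-S)^2]\to0\qquad\text{as }a,R\to\infty .
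\end{equation}

\step{Response}
Let $g_n(a)=\frac1n\E\an{M_a,A^{-1}\ph}$. Use \eqref{e:ibp} with $(F,V)=(M_a,A^{-1}\ph)$ and with $(F,V)=(\ph,A^{-1}M_a)$. This gives
\[
g_n'(a)=-\E r_a+o(1),\qquad\E r_a=g_n(a)-\mathcal C(a)+o(1).
\]
As $r_0=1-[M^2]$, we get $g_n(0)\to1$. So $g_n\to g$, where $g'=\mathcal C-g$ and $g(0)=1$. Since $\mathcal C\le1$ is nonincreasing, $g\ge\mathcal C$ and $g(\infty)=\bar q$. Thus
\begin{equation}\label{e:fdt}
\E r_a\to r(a):=-g'(a)\ge0,\qquad\int_0^\infty r(a)\,da=\bar s .
\end{equation}

We claim that $\trn(\Lambda_aJ_{a,u})\to r(a-u)$ in probability. Given $\ph_u$, this trace has mean $r_{a-u}(\ph_u)$, and it has variance $O(1/n)$ by the Gaussian Poincar\'e inequality. Under $\nu$ we have $r_{a-u}\to r(a-u)$ in $L^1$. For rational $a-u$ this is purity, and the general case follows because $\E|\ph_a-\ph_{a'}|^2\le Cn|a-a'|$ on bounded intervals. Applying \eqref{e:cons} to $|r_{a-u}-r(a-u)|$ transfers the convergence to time $u$, proving the claim.

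\step{The reaction term}
Let $N_a=\Lambda_aJ_{a,0}A$. Expand $J_{a,0}$ in its time-ordered series. The terms are words in $W$ and diagonal matrices, and the series converges uniformly in $n$ and in the path. Apply Lemma~\ref{l:sd} to each term. The leading $W$ pairs either with the final factor $A$ or with a factor $A$ inserted at some time $u$. Hence, for every path,
\begin{equation}\label{e:dyson}
\diag(\beta WN_a)=\beta^2\trn(\Lambda_aJ_{a,0})\mathbf 1+\beta^2\int_0^a\trn(\Lambda_aJ_{a,u})\diag N_u\,du,
\end{equation}
up to an error of norm $o(\sqrt n)$.

\step{The law of one site}
Put $x=\ph+y$ and $h=y+\beta WS-\beta^2\bar sS$. Let $\chi:\R^3\to\R$ be smooth and bounded, with bounded derivatives. Define $V_i=\chi(x_i,h_i,S_i)$, and let $\Psi$ be the diagonal matrix with entries $\partial_1\chi(x_i,h_i,S_i)$.

Write $\approx$ when the difference vanishes as $n\to\infty$ and then $R\to\infty$, with $a$ fixed. By \eqref{e:slow}, we may replace $\nabla V$ by $\Psi$ in \eqref{e:ibp} to this accuracy. Since $M-M_a=-\int_0^aLM_u\,du$, for $X=I$ and $X=\beta W$ we get
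\begin{equation}\label{e:X}
\tfrac1n\E\an{V,X(M-M_a)}\approx\int_0^a\E\trn(XN_u\Psi)\,du .
\end{equation}
Take $X=\beta W$ and insert \eqref{e:dyson}, replacing the traces by their limits. Then use the case $X=I$. This gives
\[
\tfrac1n\E\an{V,\beta W(M-M_a)}\approx\beta^2\,\E\trn\Psi\int_0^ar(u)\,du+\beta^2\int_0^ar(a-u)\,\tfrac1n\E\an{V,M-M_u}\,du .
\]
Now let $a\to\infty$. By \eqref{e:cauchy} and \eqref{e:fdt},
\[
\tfrac1n\E\an{V,(\beta W-\beta^2\bar sI)(M-S)}\approx\beta^2\bar s\,\E\trn\Psi .
\]
Next, \eqref{e:ibp} with $F=\ph$ gives $\frac1n\E\an{V,\ph-AM}\approx T\,\E\trn\Psi$, because $|\diag W|=O(1)$. Adding the last two relations,
\[
\tfrac1n\E\an{V,\ x-h-v\tanh x}\approx v\,\E\trn\Psi .
\]

The triples $(x_i,h_i,S_i)$, with $i$ uniform, have bounded second moments. Let $(\mathsf x,\mathsf h,\mathsf s)$ be a limit in law along subsequences, as $n\to\infty$ and then $R\to\infty$. We have shown that
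\[
\E\big(\chi\cdot(\mathsf x-\mathsf h-v\tanh\mathsf x)\big)=v\,\E\,\partial_1\chi\qquad\text{for all }\chi .
\]
So, given $(\mathsf h,\mathsf s)$, the variable $\mathsf x$ has density proportional to $e^{-(x-\mathsf h)^2/(2v)}\cosh x$. Adjoin a sign $\varsigma$ with conditional mean $\tanh\mathsf x$. Then $\varsigma$ has mean $\tanh\mathsf h$ given $(\mathsf h,\mathsf s)$, and $\mathsf x\sim\mathcal N(\mathsf h+v\varsigma,v)$ given $(\mathsf h,\mathsf s,\varsigma)$.

If $\chi$ does not depend on its first argument, then $\Psi=0$. In that case \eqref{e:X} with $X=I$, together with \eqref{e:cauchy}, gives $\E(\chi\cdot(\tanh\mathsf x-\mathsf s))=0$. Hence $\mathsf s=\tanh\mathsf h$. Since $\E\mathsf s^2=\bar q$, part (iii) holds with $\xi=\varsigma\mathsf h$.

Finally, $\E[(S-\tanh h)^2]\to0$ in the iterated limit, and $[S^2]\to\bar q$ in probability by purity and \eqref{e:cauchy}. Because
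\[
Y_\beta(h)-y=\beta W(S-\tanh h)+\beta^2\big((1-[\tanh^2h])\tanh h-\bar sS\big),
\]
part (ii) follows.
\end{proof}

\subsection{From local stationarity to relative entropy}
\begin{proof}[Proof of Theorem~\ref{t:macro}]
Let $\nu=f\rho$ be locally stationary, with $y=0$. We first show that $\KL(\nu\|\rho)=o(n)$. Draw $\ph\sim\nu$ and $\sigma\sim\mu_\ph$. Given $\sigma$, the law of $\ph$ is proportional to $f\cdot\mathcal N(A\sigma,A)$.

\step{Local fields and energy}
For any pure sequence with $y=0$, Lemma~\ref{l:noTAP} and Proposition~\ref{p:pure}(ii) force $\bar q=0$. By (iii), the law of $\sigma_i\ph_i$ then tends to $\mathcal N(T+\beta^2,T+\beta^2)$. Apply Lemma~\ref{l:pure} to $\nu$, including the observables $\E([\chi(\sigma\ph)]\mid\ph)$ for a countable convergence-determining family of smooth, bounded, Lipschitz $\chi$. The spins are independent given $\ph$. It follows that the empirical law of $(\sigma_i\ph_i)_i$ tends to this Gaussian in probability.

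In particular $\frac1n\E\an{\sigma,\ph}\to T+\beta^2$. Integration by parts given $\sigma$ shows that $\E\an{\sigma,\ph-A\sigma}=\E\an{A\sigma,\nabla\log f}=o(n)$. Hence
\begin{equation}\label{e:energy}
\beta\,\E\an{\sigma,W\sigma}=n\beta^2+o(n).
\end{equation}

\step{Estimation error}
Fix $t>0$ and observe $y=t\sigma+\sqrt t\,z$. Given $y$, the law of $\ph$ is $\nu_y\propto f\rho_y$, and given $(y,\ph)$ the law of $\sigma$ is $\mu_{\ph+y}$. Thus $\E\,\mathcal I(\nu_y\|\rho_y)=\mathcal I(\nu\|\rho)=o(n)$. The empirical law of $\sigma_i(\ph_i+y_i)$ tends in probability to the Gaussian with mean and variance $T+\beta^2+t$.

Purify $\nu_y$. Outside sets of vanishing probability, every selection of components is pure and has this same limiting law. By Proposition~\ref{p:pure}(iii) and division of characteristic functions, $\xi$ is Gaussian with mean and variance $t+\beta^2\bar q$. Therefore $\bar q=\psi(t+\beta^2\bar q)$. By \eqref{e:psi}, this equation has a unique solution $q_t$. Part (i) and Jensen's inequality give
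\[
\liminf\tfrac1n\E\big|\sigma-\E(\sigma\mid y)\big|^2\ge1-q_t .
\]

\step{Entropy}
The I-MMSE formula \cite{GSV} says that the Shannon entropy of $\sigma$ is $H(\sigma)=\frac12\int_0^\infty\E|\sigma-\E(\sigma\mid y)|^2dt$. Use Fatou's lemma and the substitution $t=\tau-\beta^2\psi(\tau)$:
\[
\liminf\frac{H(\sigma)}n\ge\frac12\int_0^\infty(1-\psi(\tau))(1-\beta^2\psi'(\tau))\,d\tau=\log2-\frac{\beta^2}4 .
\]
Here $\frac12\int_0^\infty(1-\psi)=\log2$ is the same formula for one uniform sign. By \eqref{e:energy} and (F1), the law $\nu^\sigma$ of $\sigma$ satisfies
\[
\KL(\nu^\sigma\|\mu)=n\log2-H(\sigma)-\tfrac\beta2\E\an{\sigma,W\sigma}+\log Z_n\le o(n).
\]
The chain rule and the Gaussian LSI for $\mathcal N(A\sigma,A)$ now give
\[
\KL(\nu\|\rho)\le\KL(\nu^\sigma\|\mu)+\tfrac12\|A\|\,\mathcal I(\nu\|\rho)=o(n).
\]

\step{Conclusion}
The sequences $W_n$ and $\nu_n$ were arbitrary. So for each $\eps$ there is $\delta>0$ such that, w.h.p., $\mathcal I(\nu\|\rho)\le\delta n$ implies $\KL(\nu\|\rho)\le\eps n$.

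For the remaining $\nu$, note that $\rho$ is the tilt of $\mathcal N(0,A)$ by $\sum_i\log\cosh\ph_i$. This function is nonnegative and $\sqrt n$-Lipschitz, and the normalizing constant is at most $e^{Cn}$. The Gaussian LSI therefore gives $\KL(\nu\|\rho)\le C(\mathcal I(\nu\|\rho)+n)$, which is at most $C(1+1/\delta)\,\mathcal I(\nu\|\rho)$. Take $f$ proportional to $g^2$, and pass to general $g$ by approximation.
\end{proof}

\section{Proofs of the main results}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:hs}]
Take $T$, $c$ and $\mathcal K$ from Theorem~\ref{t:local}, and apply Theorem~\ref{t:macro} with $\eps=c/2$. Write $\mathcal E(g)=\int|\nabla g|^2d\rho$, and let $\|\cdot\|$ be the norm of $L^2(\rho)$. Set
\[
\vartheta=\frac\pi2\min\Big\{1,\frac{\operatorname{dist}(\cdot,\mathcal K)}{c\sqrt n}\Big\},\qquad g_1=g\cos\vartheta,\qquad g_2=g\sin\vartheta .
\]
Then $g^2=g_1^2+g_2^2$, and the IMS localization identity reads
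\begin{equation}\label{e:ims}
\mathcal E(g_1)+\mathcal E(g_2)=\mathcal E(g)+\int g^2|\nabla\vartheta|^2d\rho\le\mathcal E(g)+\frac Cn\|g\|^2 .
\end{equation}
Theorem~\ref{t:local} applies to $g_1$. The function $g_2$ vanishes outside a set of measure at most $e^{-cn}$, so $\Ent_\rho(g_2^2)\ge cn\|g_2\|^2$ by Jensen's inequality. This absorbs the defect in Theorem~\ref{t:macro}:
\begin{equation}\label{e:bad}
cn\|g_2\|^2\le\Ent_\rho(g_2^2)\le C\mathcal E(g_2).
\end{equation}
Entropy is convex and homogeneous, hence subadditive. We obtain
\[
\Ent_\rho(g^2)\le\Ent_\rho(g_1^2)+\Ent_\rho(g_2^2)\le C\mathcal E(g)+2\|g\|^2 .
\]

Next, subtract a constant from $g$ so that $\int g_1\,d\rho=0$. By Theorem~\ref{t:local}, \eqref{e:bad} and \eqref{e:ims},
\[
\|g\|^2=\|g_1\|^2+\|g_2\|^2\le C\mathcal E(g)+\frac Cn\|g\|^2 .
\]
For large $n$ this gives $\Var_\rho g\le C\mathcal E(g)$. Now (F3) removes the term $2\|g\|^2$.
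\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\bar f(\ph)=\E_{\mu_\ph}f$, so that
\begin{equation}\label{e:chain}
\Ent_\mu f=\Ent_\rho\bar f+\E_\rho\Ent_{\mu_\ph}f .
\end{equation}
The gradient of $\bar f$ is the covariance of $f$ and $\sigma$ under $\mu_\ph$. This product measure is $1$-sub-Gaussian, so $|\nabla\bar f|^2\le2\bar f\,\Ent_{\mu_\ph}f$. Applying Theorem~\ref{t:hs} to $\bar f^{1/2}$ gives
\begin{equation}\label{e:conserve}
\Ent_\mu f\le C\,\E_\rho\Ent_{\mu_\ph}f .
\end{equation}
Each product measure $\mu_\ph$ satisfies \eqref{e:block} with constant $1$, by Shearer's inequality (see \cite{CP}). Conditioning on $\ph$ in addition to $\sigma_{B^c}$ can only decrease the average entropy of $f$. This proves \eqref{e:block}. Finally, every measure on $\{\pm1\}$ satisfies $\Ent(g^2)\le\frac12(g(1)-g(-1))^2$, which gives \eqref{e:lsi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
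Let $\nu=f\mu$. Resampling block $B$ reduces $\KL(\nu\|\mu)$ by exactly $\Ent_Bf$. So (i) follows from convexity and \eqref{e:block}. For (ii), single-site factorization gives $\Ent_\mu(e^{\theta F})\le C\theta^2\sum_ic_i^2\,\E_\mu e^{\theta F}$, and Herbst's argument applies.

For (iii), note that \eqref{e:conserve} remains true with $T$ replaced by $2$. Indeed, the field for $T$ is the field for $2$ plus a conditionally independent observation $\mathcal N((T-2)\sigma,(T-2)I)$. The sum is a sufficient statistic for the pair, and revealing less can only increase the right side of \eqref{e:conserve}.

By \eqref{e:chain} and data processing, one iteration of Algorithm 1 therefore contracts $\KL(\cdot\|\mu)$ by a factor $1-1/C$. Initially $\KL(\delta_\sigma\|\mu)\le4n$. Pinsker's inequality completes the proof.
\end{proof}

\end{document}
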